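\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\fr}{\mathrm{fr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Betti Numbers of Orbit Spaces]{A Linear Bound on the Betti Numbers of Orbit Spaces over Arbitrary Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that dividing a $d$--dimensional complex by a finite group, or by a compact Lie group, multiplies its total Betti number by at most a constant depending only on $d$. The coefficients lie in any field, and the constant depends neither on the group nor on the field. This makes a classical inequality of Floyd uniform in the group, and carries the transfer inequality, up to a constant, from characteristic $0$ to all characteristics. The main new ingredient is an exponential decay estimate for actions of elementary abelian groups.
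\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact Lie group, possibly finite, and let $X$ be a finite $G$--CW complex whose dimension as a topological space is $d$. For a field $\F$, write
\[
b(X;\F):=\sum_i\dim_\F H_i(X;\F).
\]
Compact smooth $G$--manifolds are of this form \cite{Ill83}, and so are finite regular covers of finite complexes, with $G$ the group of deck transformations.

A basic problem in the theory of transformation groups is to control the homology of $X/G$ by that of $X$. If $G$ is finite and $\F$ has characteristic $0$, the transfer gives $b(X/G;\F)\le b(X;\F)$. Lens spaces show that this fails in characteristic $p$. The classical substitute comes from the inequalities of Floyd \cite{Flo52}:

\begin{thm}[Floyd, 1952]\label{thm:floyd}
If $G=\Z/p$, then $b(X/G;\F_p)\le (d+1)\,b(X;\F_p)$.
\end{thm}

Iterating this along a Sylow subgroup gives a bound for every finite group, with a constant that tends to infinity with the order of the Sylow subgroup. Further inequalities for $p$--groups were found by May \cite{May87}. Basu and Riener \cite{BR17} took up the quantitative problem for orbit spaces of real varieties, and treated products of symmetric groups. One case has long been known to be independent of the group: by Oliver's proof \cite{Oli76} of the Conner conjecture \cite{Con60}, the orbit space of an acyclic $X$ is acyclic. These results leave open whether $b(X/G;\F)$ is always bounded in terms of $d$ and $b(X;\F)$ alone.

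We answer this question, with the best possible dependence on $b(X;\F)$.

\begin{thm}\label{thm:main}
For every $d$ there is a constant $C_d$ such that, for every compact Lie group $G$, every finite $G$--CW complex $X$ of dimension at most $d$, and every field $\F$,
\[
b(X/G;\F)\ \le\ C_d\, b(X;\F).
\]
One can take $C_d=2^{O(d^2)}$. If $G$ is finite, then $X$ may have infinitely many cells.
\end{thm}

As far as we know, this is new already for free actions of finite groups. In that case it says that the total mod-$p$ Betti number cannot drop by more than a factor $C_d$ in a finite regular cover, whatever its degree.

The closest earlier result is due to Kapon and Slutsky \cite[Thm.~1.3]{KS26}. In their work on negatively curved orbifolds, they bounded the Betti numbers of $S^d/G$ in terms of $d$ for all finite groups acting \emph{linearly}. Their idea is to isolate a normal subgroup whose effect on homology does not depend on its order. What remains is a group of bounded size, which they handle one factor $\Z/p$ at a time, using the Smith--Floyd inequality, the Cartan--Leray spectral sequence and the transfer. We follow this plan.

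The difficulty is to find the normal subgroup. In \cite{KS26} it is abelian and comes from Jordan's theorem. For actions on a given manifold one still has the rank bound of Mann and Su \cite{MS63} and the bound on stabilizers of \cite{CMPS}, with constants that depend on the manifold. For complexes there is no restriction on the group at all, since every finite group acts faithfully on a finite tree. We therefore choose abelian normal subgroups separately on different strata of the action, and count the homology of all strata together.

For $K\le G$, let $X^{>K}$ be the set of points whose stabilizer strictly contains $K$. Our main input is the following bound.

\begin{thm}\label{thm:strata}
For every $d$ there is a constant $\kappa_d=2^{O(d^2)}$ such that, for every prime $p$, every finite $p$--group $G$, and every $G$--CW complex $X$ of dimension at most $d$,
\[
\sum_{(K)} b\bigl(X^K/N_G(K),\,X^{>K}/N_G(K);\F_p\bigr)\ \le\ \kappa_d\, b(X;\F_p).
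\]
The sum is over the conjugacy classes of subgroups of $G$.
\end{thm}

The plan above bounds the strata on which the abelian group has order $p^s$, with a loss that is polynomial in $s$. To sum over $s$, we prove that for an elementary abelian group the orbits of size $p^t$ carry an amount of homology that is exponentially small in $t$ (Theorem~\ref{thm:decay}).

Theorem~\ref{thm:strata} also bounds the number of orbit types on a manifold, in the way that the Riemann--Hurwitz formula bounds the number of branch points on a surface. This may be compared with \cite{CMPS}, where the stabilizers themselves are counted, for a subgroup of bounded index.

\begin{cor}\label{cor:types}
A finite $p$--group acting smoothly on a closed $d$--manifold $M$ has at most $2\kappa_d\, b(M;\F_p)$ conjugacy classes of point stabilizers.
\end{cor}

\subsection{Wild Actions and the Size of the Constant}

A continuous action of a finite group need not preserve any cell structure. The constructions in our proof are functorial, so they pass to \v{C}ech homology and cover such actions too.

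\begin{thm}\label{thm:cech}
The inequality of Theorem~\ref{thm:main} holds, in \v{C}ech homology, for every continuous action of a finite group on a compact metrizable space of covering dimension at most $d$.
\end{thm}

In particular, the quotients of $S^d$ by arbitrary finite groups of homeomorphisms have bounded Betti numbers. For linear actions on spheres, the constant of \cite{KS26} is smaller than ours.

The trivial action shows that the dependence on $b(X;\F)$ cannot be better than linear. The constant must grow at least exponentially with $d$: the group $(\Z/p)^m$ acts on $(S^3)^m$ with quotient a product of lens spaces, so $C_d\ge 2^{\lfloor d/3\rfloor}$. We do not know whether $C_d=2^{O(d)}$ is possible.

\section{Actions of finite $p$--groups on chain complexes}\label{sec:algebra}

In this section $G$ is a finite $p$--group, $\F$ is a field of characteristic $p$, and $d\ge1$. Extending scalars does not change Betti numbers, so we assume that $\F$ is infinite. A \emph{complex} is a chain complex of $\F$--vector spaces concentrated in degrees $0,\dots,d$. We write $b_i(D)=\dim H_i(D)$, and we write $b_{\ge i}(D)$, $b_{>i}(D)$ and $b(D)$ for the sums of the $b_j(D)$ over $j\ge i$, over $j>i$, and over all $j$. The complex we start from is always assumed to have finite $b$, since otherwise there is nothing to prove.

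An \emph{admissible $G$--complex} is a complex $D$ with a $G$--action and a homogeneous basis of \emph{cells} permuted by $G$, such that $G_\sigma\le G_\tau$ whenever the coefficient $[\sigma:\tau]$ of $\tau$ in $\partial\sigma$ is nonzero. The cellular chain complex of a $G$--CW complex is admissible. Our goal is to bound $b(D^G)$, where $D^G$ is the subcomplex of invariant chains.

\subsection{Invariant chains and orbit types}

The orbit sums $\hat\sigma:=\sum_{g\in G/G_\sigma}g\sigma$ form a basis of $D^G$. For a conjugation-invariant family $\mathcal K$ of subgroups, let $D^G[\mathcal K]$ be the span of the $\hat\sigma$ with $G_\sigma\in\mathcal K$.

\begin{lem}\label{lem:split}
Let $D$ be an admissible $G$--complex.
\begin{enumerate}[label=(\arabic*)]
\item Each $D^G[\mathcal K]$ is a subcomplex. Thus $D^G$ is a direct sum of subcomplexes indexed by the conjugacy classes of subgroups.
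\item The complex of coinvariants satisfies $b(D_G)\le b(D^G)$.
\item For $A\le G$, the complex $D^A$, with the $A$--orbit sums as cells, is an admissible $N_G(A)$--complex.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\bar\sigma$ be the image of $\sigma$ in $D_G$. Then
\begin{equation}\label{eq:boundary}
\partial\hat\sigma=\sum_\tau[\sigma:\tau]\,|G_\tau:G_\sigma|\,\hat\tau,
\qquad
\partial\bar\sigma=\sum_\tau[\sigma:\tau]\,\bar\tau .
\end{equation}
The index $|G_\tau:G_\sigma|$ vanishes in $\F$ unless $G_\tau=G_\sigma$, which proves (1). Filter $D_G$ by the subcomplexes spanned by the $\bar\sigma$ with $|G_\sigma|\ge p^j$. By \eqref{eq:boundary} the associated graded complex is isomorphic to $D^G$, which proves (2). For (3), the stabilizer of the orbit $A\sigma$ in $N_G(A)$ is $A\,(G_\sigma\cap N_G(A))$, and this group preserves $A\tau$ whenever $[\sigma:\tau]\ne0$.
\end{proof}

\subsection{A polynomial bound for short orbits}

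For $n\ge0$ put
\[
w_n(D):=\sum_i\binom{n+i}{i}b_i(D),
\]
and put $w_n(D):=0$ for $n<0$. For $n\ge0$ we have
\begin{equation}\label{eq:weights}
b(D)\ \le\ w_n(D)\ \le\ (n+1)^d\,b(D).
\end{equation}

\subsubsection{The cyclic case}

The next lemma is Floyd's argument \cite{Flo52}, stated for an operator that need not come from a group element.

\begin{lem}\label{lem:floyd}
Let $P$ be a complex with a chain map $x$ such that $x^p=0$. Let $P^{\fix}\subset\ker x$ be a subcomplex such that $P/P^{\fix}$ is free over $\F[x]/(x^p)$ in each degree, and put $P^{\fr}:=x^{p-1}P$. Then:
\begin{enumerate}[label=(\arabic*)]
\item $w_n(P^{\fix})+w_{n-1}(P^{\fr})\le w_n(P)$ for all $n\in\Z$;
\item the kernel of $H_i(P^{\fr})\to H_i(P)$ has dimension at most $b_{>i}(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
In each degree, $P$ is the direct sum of $P^{\fix}$ and a free module. Hence there are exact sequences of complexes
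\[
0\to P^{\fix}\oplus P^{\fr}\to P\xrightarrow{\ x\ }xP\to0,
\qquad
0\to P^{\fix}\oplus xP\to P\xrightarrow{x^{p-1}}P^{\fr}\to0 .
\]
With $e_i:=\max\{b_i(P^{\fr}),b_i(xP)\}$, they give $e_i+b_i(P^{\fix})\le b_i(P)+e_{i+1}$. Since $e_{d+1}=0$, descending induction yields
\begin{equation}\label{eq:floyd}
e_i+b_{\ge i}(P^{\fix})\ \le\ b_{\ge i}(P).
\end{equation}
Assertion (1) is trivial for $n<0$, and for $n=0$ it follows from the case $i=0$. For $n\ge1$, multiply \eqref{eq:floyd} by $\binom{n-1+i}{i}$, sum over $i$, and use $\sum_{i\le j}\binom{n-1+i}{i}=\binom{n+j}{j}$. By the first exact sequence, the kernel in (2) has dimension at most $e_{i+1}\le b_{>i}(P)$.
\end{proof}

If $P$ is an admissible complex for $\langle g\rangle\cong\Z/p$, the lemma applies with $x=g-1$ and with $P^{\fix}$ the span of the fixed cells. In this case $P^{\fr}$ is spanned by the sums over the free orbits, and $P^{\langle g\rangle}=P^{\fix}\oplus P^{\fr}$.

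\subsubsection{From $\Z/p$ to $p$--groups}

In Lemma~\ref{lem:floyd}(1), passing to fixed cells costs nothing. Iteration therefore gives a bound in terms of the size of the orbits, instead of the order of the group as in \cite[\S2.3]{KS26}.

\begin{prop}\label{prop:short}
Let $D$ be an admissible $G$--complex, and let $\mathcal K$ be the family of subgroups of index at most $p^n$. Then $b(D^G[\mathcal K])\le(n+1)^d\,b(D)$.
\end{prop}

\begin{proof}
Choose normal subgroups $1=A_0<A_1<\dots<A_m=G$ with successive indices $p$. Let $P_{j,s}\subset D^{A_j}$ be spanned by the sums over the $A_j$--orbits of size $p^s$. By Lemma~\ref{lem:split}, this is an admissible complex for $A_{j+1}/A_j$, and
\[
P_{j+1,s}=P_{j,s}^{\fix}\oplus P_{j,s-1}^{\fr}.
\]
By Lemma~\ref{lem:floyd}(1), the number $\sum_s w_{n-s}(P_{j,s})$ does not increase with $j$. It equals $w_n(D)$ for $j=0$, and it is at least $b(D^G[\mathcal K])$ for $j=m$. Now use \eqref{eq:weights}.
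\end{proof}

\subsection{Exponential decay in the elementary abelian case}

Set $r_i:=100^{i+1}$ and $\theta:=2^{1/(r_d+1)}$.

\begin{thm}\label{thm:decay}
There is a constant $a_d=2^{O(d^2)}$ with the following property. Let $E$ be an elementary abelian $p$--group and $D$ an admissible $E$--complex. Let $J(t)\subset D^E$ be spanned by the sums over the orbits of size $p^t$. Then
\[
b(J(t))\ \le\ a_d\,\theta^{-t}\,b(D)\qquad\text{for all }t\ge0.
\]
\end{thm}

The proof uses generic shifted subgroups, a device of Dade \cite{Dad78} and Carlson \cite{Car83}. Lemma~\ref{lem:gain} below is in the spirit of the Shalen--Wagreich estimate for the first homology of elementary abelian covers \cite{SW92}.

\begin{proof}
Let $g_1,\dots,g_m$ be a basis of $E$, and let $I\subset\F[E]$ be the augmentation ideal. For a subgroup $K$ of index $p^t$, the span of the elements $g_j-1$ maps onto the $t$--dimensional space $I\,\F[E/K]/I^2\,\F[E/K]$. Since $\F$ is infinite, we can choose $x_1,\dots,x_m$ in this span so that, for every $t$ and every such $K$, the elements $x_1,\dots,x_t$ map to a basis. Put $x_j:=0$ for $j>m$. The $x_j$ commute and satisfy $x_j^p=0$. Comparing dimensions, we obtain
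\[
\F[E/K]\ \cong\ \F[x_1,\dots,x_t]/(x_1^p,\dots,x_t^p).
\]

Put $\pi_s:=(x_1\cdots x_s)^{p-1}$ and $D(s):=\pi_sD$. These are subcomplexes, with $D=D(0)\supset D(1)\supset\cdots$ and $D(m+1)=0$. Let $M\cong\F[E/K]$ be the span of an orbit of cells of size $p^t$. The isomorphism above shows:
\begin{enumerate}[label=(\roman*)]
\item if $s\le t$, then $M$ is free over $\F[x_1,\dots,x_s]/(x_1^p,\dots,x_s^p)$;
\item if $s=t$, then $\pi_sM=I^{s(p-1)}M$ is the line spanned by the orbit sum;
\item if $s>t$, then $\pi_sM=I^{s(p-1)}M=0$.
\end{enumerate}
Thus $J(s)$ is a subcomplex of $D(s)$ killed by $x_{s+1}$, and $D(s)/J(s)$ is free over $\F[x_{s+1}]/(x_{s+1}^p)$. So Lemma~\ref{lem:floyd} applies with $P=D(s)$, $P^{\fix}=J(s)$ and $P^{\fr}=D(s+1)$. Its first part gives
\begin{equation}\label{eq:poly}
b(J(s))\ \le\ b(D(s))\ \le\ w_s(D)\ \le\ (s+1)^d\,b(D).
\end{equation}
Write $T_i(s):=b_i(D(s))$ and $T_{>i}(s):=b_{>i}(D(s))$, with $T_{-1}(s)=0$.

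\begin{lem}\label{lem:gain}
For all $s\ge0$, $r\ge1$ and $i\ge 0$,
\[
r\,T_i(s+r+1)\ \le\ T_{i-1}(s+r)+T_i(s)+r\sum_{u=s}^{s+r}T_{>i}(u).
\]
\end{lem}

\begin{proof}
Put $q:=s+r$. For $s<l\le q$, let $y_l$ be the monomial obtained from $\pi_{q+1}$ by lowering the exponent of $x_l$ to $p-2$. Consider the subcomplex
\[
\mathcal E:=D(q)+\sum_{s<l\le q}y_lD\ \subset\ D(s).
\]
For $s<l,l'\le q$ we have $x_lD(q)=0$, $x_ly_l=\pi_{q+1}$, and $x_{l'}y_l=0$ if $l'\neq l$. Hence $\xi(c):=(x_{s+1}c,\dots,x_qc)$ defines a surjective chain map $\mathcal E\to D(q+1)^{\oplus r}$ which vanishes on $D(q)$.

We claim that $\ker\xi=D(q)$. It suffices to show that $\pi_{q+1}c=0$ implies $y_lc\in D(q)$, and we may assume that $c$ lies in the span $M$ of a single orbit, of size $p^t$. If $t>q$, then $c\in(x_1,\dots,x_{q+1})M$ by (i), so $y_lc\in\pi_{q+1}M\subset D(q)$. If $t\le q$, note that $y_l$ has degree $(q+1)(p-1)-1\ge q(p-1)$. Then $y_lc\in I^{q(p-1)}M=\pi_qM$ by (ii) and (iii). This proves the claim.

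The long exact sequence now gives
\[
r\,T_i(q+1)\ \le\ T_{i-1}(q)+\dim\xi_*H_i(\mathcal E).
\]
Let $Z$ be the kernel of $H_i(\mathcal E)\to H_i(D(s))$, and let $Z'$ be the kernel of $H_i(D(q+1))\to H_i(D(s))$. The codimension of $Z$ is at most $T_i(s)$. Each $x_l$ is a chain map from $D(s)$ to itself, so $\xi_*Z\subset (Z')^{\oplus r}$. Therefore
\[
\dim\xi_*H_i(\mathcal E)\ \le\ T_i(s)+r\dim Z'.
\]
Finally, Lemma~\ref{lem:floyd}(2), applied to each inclusion $D(u+1)\subset D(u)$, gives $\dim Z'\le\sum_{u=s}^qT_{>i}(u)$.
\end{proof}

Set $U_i:=\sum_s\theta^sT_i(s)$ and $V_i:=\sum_{j\ge i}U_j$. These numbers are finite. Let $4\le r\le r_d$, so that $\theta^{r+1}\le2$. Multiply the inequality of Lemma~\ref{lem:gain} by $\theta^{s+r+1}/r$ and sum over $s\ge0$. Bounding the first $r+1$ terms of $U_i$ by \eqref{eq:poly}, we get
\[
U_i\ \le\ \frac2r\,(U_{i-1}+U_i)+2(r+1)V_{i+1}+2(r+1)^{d+1}b(D).
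\]
Take $r=r_i$, absorb the term $\frac2rU_i$, and add $V_{i+1}$ to both sides:
\begin{equation}\label{eq:recursion}
V_i\ \le\ \frac4{r_i}\,U_{i-1}+(4r_i+5)V_{i+1}+4(r_i+1)^{d+1}b(D).
\end{equation}
Define $c_{d+1}:=0$ and $c_i:=2(4r_i+5)c_{i+1}+8(r_i+1)^{d+1}$. We show by descending induction that
\[
V_i\ \le\ \frac8{r_i}\,U_{i-1}+c_i\,b(D).
\]
This holds for $i=d+1$, since $V_{d+1}=0$. If it holds for $i+1$, then
\[
(4r_i+5)V_{i+1}\ \le\ \tfrac12V_i+(4r_i+5)c_{i+1}b(D),
\]
because $U_i\le V_i$ and $8(4r_i+5)\le r_{i+1}/2$. Inserting this in \eqref{eq:recursion} gives the statement for $i$.

Since $U_{-1}=0$, the case $i=0$ reads $\sum_s\theta^s\,b(D(s))\le c_0\,b(D)$. By \eqref{eq:poly}, the theorem holds with $a_d:=c_0=2^{O(d^2)}$.
\end{proof}

\subsection{Reduction to abelian normal subgroups, stratum by stratum}

We now construct the substitute for Jordan's theorem. A \emph{triple} $(H,A,N)$ consists of subgroups $N\le A\le H\le G$ such that $N$ and $A$ are normal in $H$ and $A/N$ is abelian of exponent dividing $p^2$. Its \emph{level} is $s:=\log_p|A:N|$. It is \emph{maximal} if $A/N$ is maximal among the abelian normal subgroups of $H/N$ of exponent dividing $p^2$.

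For an admissible $G$--complex $D$, let $D(A,N):=D^A[\{N\}]$. This is the span of the $A$--orbit sums of the cells with $G_\sigma\cap A=N$. By Lemma~\ref{lem:split}, it is an admissible $H/A$--complex.

\begin{prop}\label{prop:triples}
There is a finite collection $\mathcal T$ of maximal triples, depending only on $G$, such that the following hold for every admissible $G$--complex $D$.
\begin{enumerate}[label=(\arabic*)]
\item If $(H,A,N)\in\mathcal T$ and $K\le G$ satisfies $K\cap A=N$, then $K\le H$.
\item The maps $c\mapsto\sum_{g\in G/H}gc$ give an isomorphism
\[
\bigoplus_{(H,A,N)\in\mathcal T}D(A,N)^H\ \cong\ D^G .
\]
\item For every $n\ge0$, the sum of $|G:H|\,b(D(A,N))$ over the triples in $\mathcal T$ of level at most $n$ is at most $(n+1)^d\,b(D)$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with the single triple $(G,1,1)$. We modify the collection step by step, preserving (1), (2) and the inequalities
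\begin{equation}\label{eq:potential}
\sum_{(H,A,N)}|G:H|\;w_{n-s}(D(A,N))\ \le\ w_n(D),
\end{equation}
where $s$ denotes the level of the triple.

Suppose that $(H,A,N)$ is not maximal. Since $H$ is a $p$--group, there is $A'\triangleleft H$ containing $A$ with index $p$ such that $A'/N$ is abelian of exponent dividing $p^2$. Consider the subgroups $N'\le A'$ with $N'\cap A=N$. They are all normal in $A'$. Replace $(H,A,N)$ by the triples $(N_H(N'),A',N')$, with one $N'$ from each $H$--conjugacy class. The triple with $N'=N$ has level $s+1$, and the others have level $s$.

If $K\cap A'=N'$, then $K\cap A=N$, so $K\le H$. Hence $K$ normalizes $K\cap A'=N'$, and (1) is preserved. For the action of $A'/A\cong\Z/p$ on $P:=D(A,N)$ we have
\[
P^{\fr}=D(A',N),\qquad P^{\fix}=\bigoplus_{N'\ne N}D(A',N'),\qquad P^{A'}=P^{\fr}\oplus P^{\fix}.
\]
The group $H$ permutes these summands as it permutes the subgroups $N'$. Taking $H$--invariants shows that (2) is preserved. The class of $N'$ accounts for $|H:N_H(N')|$ isomorphic summands, so \eqref{eq:potential} is preserved by Lemma~\ref{lem:floyd}(1).

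Each step replaces a triple by finitely many triples with a larger middle group, so the process stops. At that point all triples are maximal, and (3) follows from \eqref{eq:potential} and \eqref{eq:weights}.
\end{proof}

By (1), the isomorphism in (2) sends $H$--orbit sums to $G$--orbit sums. It therefore identifies $D(A,N)^H$ with $D^G[\mathcal K]$, where $\mathcal K$ consists of the conjugates of the subgroups $K$ with $K\cap A=N$.

To study maximal triples we use four known facts about a finite $p$--group $\Gamma$. The \emph{rank} of $\Gamma$ is the least $R$ such that every subgroup is generated by $R$ elements. We write $\Phi(\Gamma)=\Gamma^p[\Gamma,\Gamma]$ for the Frattini subgroup, and $\Phi^j$ for the $j$--th iterate of $\Phi$.

\begin{enumerate}[label=(G\arabic*)]
\item (Alperin \cite{Alp64}.) If $\bar A$ is maximal among the abelian normal subgroups of $\Gamma$ of exponent dividing $p^2$, then every element of order at most $p^2$ which centralizes $\bar A$ lies in $\bar A$.
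\item (Halasi--Podoski--Pyber--Szab\'o \cite{HPPS}; see also \cite[\S3]{CMPS}.) If every elementary abelian subgroup of $\Gamma$ has rank at most $s$, then $\Gamma$ has rank at most $\frac12s^2+2s+1\le(s+1)^2$.
\item (Symonds \cite{Sym21}, in a weakened form.) There is an absolute constant $\gamma\ge1$ such that, if $\Gamma$ has rank at most $R$ with $R\ge1$, then $\sum_{j\le d}\dim H_j(\Gamma;\F)\le(\gamma R^2)^d$.
\item (Lubotzky--Mann; see \cite[2.9, 2.11 and 2.12]{DDMS}.) Let $s\ge1$, and let $V$ be the intersection of the kernels of all homomorphisms $\Gamma\to \mathrm{GL}_s(\F_p)$. Then $\Phi^{\lceil\log_2s\rceil}(\Gamma)\le V$. If $Q\triangleleft\Gamma$ lies in $\Phi(V)$ and is generated by $\rho\le s$ elements, then $Q$ is powerful, and so has rank at most $\rho$.
\end{enumerate}

Given a maximal triple $(H,A,N)$, let $B/N$ be the centralizer of $A/N$ in $H/N$. By (G1), every nontrivial subgroup of $B/N$ meets $A/N$ nontrivially. Hence, for every $K\le G$,
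\begin{equation}\label{eq:free}
K\cap A=N\quad\Longrightarrow\quad K\cap B=N .
\end{equation}
The group $B$ plays the role of the Jordan subgroup in \cite{KS26}. Its index in $H$ is controlled by the level, and its order does not matter.

\begin{lem}\label{lem:leaf}
If $(H,A,N)$ is maximal of level $s$, then
\[
b\bigl(D(A,N)^H\bigr)\ \le\ \gamma^d(s+1)^{6d}\,b(D(A,N)).
\]
\end{lem}

\begin{proof}
Put $P:=D(A,N)$. By \eqref{eq:free}, the group $B/A$ permutes the cells of $P$ freely. So $P^B$ is isomorphic to the complex of coinvariants, and there is a Cartan--Leray spectral sequence
\[
H_j\bigl(B/A;H_i(P)\bigr)\ \Longrightarrow\ H_{i+j}(P^B).
\]
Only the terms with $j\le d$ contribute. The composition factors of $H_i(P)$ are trivial modules, so the term on the left has dimension at most $b_i(P)\dim H_j(B/A;\F)$. By (G1), every elementary abelian subgroup of $B/N$ lies in $A/N$. By (G2), the group $B/N$, and hence $B/A$, has rank at most $(s+1)^2$. Now (G3) gives
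\[
b(P^B)\le\gamma^d(s+1)^{4d}\,b(P).
\]
Finally, $H/B$ embeds in $\mathrm{Aut}(A/N)$, so its order is at most $p^{s^2}$. Proposition~\ref{prop:short} gives $b(P^H)\le(s^2+1)^d\,b(P^B)$.
\end{proof}

This estimate will suffice when the level is small or when $|G:H|$ is large. In the remaining case, we find long orbits near the top of the Frattini series $G_\ell:=\Phi^\ell(G)$.

\begin{lem}\label{lem:frattini}
Let $(H,A,N)$ be maximal of level $s\ge1$. Write $|G:H|=p^\mu$ and $L:=\mu+\lceil\log_2s\rceil+1$. If $K\le G$ satisfies $K\cap A=N$, then
\[
|G:G_{L+1}K|\ \ge\ p^{s/2}.
\]
\end{lem}

\begin{proof}
There is a chain of subgroups from $G$ down to $H$ with $\mu$ steps of index $p$, so $G_\mu\le H$. Put $\Gamma:=H/N$, $\bar A:=A/N$ and $Q:=G_LN/N$, and let $V$ be as in (G4). Then $Q\triangleleft\Gamma$ and $Q\le\Phi(V)$.

The group $V$ acts trivially on $\bar A/\bar A^p$ and on $\bar A^p$, since both are elementary abelian of rank at most $s$. The automorphisms of $\bar A$ with this property form an elementary abelian group. Hence $\Phi(V)$ centralizes $\bar A$, and so $G_L\le B$. By \eqref{eq:free}, for $j\in\{L,L+1\}$ we have
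\[
G_j\cap K=G_j\cap N,\qquad B\cap G_jK=G_jN .
\]
The first equality gives
\[
|G_LK:G_{L+1}K|=|G_LN:G_{L+1}N|=|Q:\Phi(Q)|=:p^\rho .
\]
If $\rho>s$ we are done. Otherwise $Q$ has rank at most $\rho$ by (G4), so $|\bar A\cap Q|\le p^{2\rho}$. The second equality gives
\[
|\bar A:\bar A\cap Q|=|A:A\cap G_LK|\le|G:G_LK| .
\]
Therefore $p^s\le p^{2\rho}\,|G:G_LK|\le|G:G_{L+1}K|^2$.
\end{proof}

\subsection{Combining the estimates}

\begin{thm}\label{thm:algebraic}
There is a constant $\kappa_d=2^{O(d^2)}$, independent of $p$, such that $b(D^G)\le\kappa_d\,b(D)$ for every finite $p$--group $G$ and every admissible $G$--complex $D$.
\end{thm}

\begin{proof}
Put $\Lambda(s):=(7d+3)\log_2(s+1)+3$. Choose positive integers $t_0$ and then $s_0$ such that
\begin{gather}
\sum_{t\ge t_0}t\,(t^2+1)^d\,a_d\,\theta^{-t}\ \le\ \frac12,\label{eq:t0}\\
\frac{s}{2\Lambda(s)}\ \ge\ \max\{t_0,\Lambda(s)\}\qquad\text{for all }s>s_0.\label{eq:s0}
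\end{gather}
Since $a_d=2^{O(d^2)}$ and $1/\log\theta=2^{O(d)}$, both can be taken of size $2^{O(d)}$. Set
\[
\kappa_d:=4\gamma^d(s_0+1)^{7d}.
\]
We argue by induction on $|G|$, the case $G=1$ being clear. Decompose $D^G$ as in Proposition~\ref{prop:triples}(2), and sort the triples into two classes.

\medskip\noindent
\textbf{Case 1: triples with $s\le s_0$ or $|G:H|\ge(s+1)^{7d+2}$.}
By Lemma~\ref{lem:leaf} and Proposition~\ref{prop:triples}(3), the triples of level at most $s_0$ contribute at most $\gamma^d(s_0+1)^{7d}\,b(D)$ to $b(D^G)$. For each $s>s_0$, the triples of level $s$ with $|G:H|\ge(s+1)^{7d+2}$ contribute at most $\gamma^d(s+1)^{-2}\,b(D)$. The total is at most $\frac12\kappa_d\,b(D)$.

\medskip\noindent
\textbf{Case 2: the remaining triples.}
For $\ell,t\ge0$, consider the conjugation-invariant family
\[
\mathcal K_{\ell,t}:=\bigl\{K\le G:\ |G_\ell K:G_{\ell+1}K|=p^t,\ \ |G:G_\ell K|\le p^{t^2}\bigr\}.
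\]
Let $(H,A,N)$ be one of the remaining triples, and let $K\cap A=N$. The number $L$ of Lemma~\ref{lem:frattini} satisfies $L+1\le\Lambda(s)$. Choose $\ell\in\{0,\dots,L\}$ for which $p^t:=|G_\ell K:G_{\ell+1}K|$ is largest. By that lemma and \eqref{eq:s0},
\[
t\ \ge\ \frac{s}{2(L+1)}\ \ge\ \max\{t_0,L+1\}.
\]
Thus $\ell<t$ and $|G:G_\ell K|\le p^{\ell t}\le p^{t^2}$, so $K\in\mathcal K_{\ell,t}$. By Lemma~\ref{lem:split}(1) and the remark after Proposition~\ref{prop:triples}, the remaining triples together contribute at most
\begin{equation}\label{eq:remaining}
\sum_{t\ge t_0}\ \sum_{0\le \ell<t}b\bigl(D^G[\mathcal K_{\ell,t}]\bigr).
\end{equation}

Fix $\ell$ and $t$. The elementary abelian group $G_\ell/G_{\ell+1}$ acts admissibly on $D^{G_{\ell+1}}$. If $\sigma$ has stabilizer $K$, then the cell of $D^{G_{\ell+1}}$ determined by $\sigma$ has an orbit of size $|G_\ell K:G_{\ell+1}K|$. Let $J(t)\subset D^{G_\ell}$ be the complex of Theorem~\ref{thm:decay} for this action. Since $G_{\ell+1}$ is a proper subgroup of $G$, that theorem and the induction hypothesis give
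\[
b(J(t))\ \le\ a_d\,\theta^{-t}\,b(D^{G_{\ell+1}})\ \le\ a_d\,\theta^{-t}\kappa_d\,b(D).
\]
Now $J(t)$ is an admissible $G$--complex, in which the cell determined by $\sigma$ has an orbit of size $|G:G_\ell K|$. So $D^G[\mathcal K_{\ell,t}]$ is the part of $J(t)^G$ spanned by the sums over orbits of size at most $p^{t^2}$. Proposition~\ref{prop:short} gives
\[
b\bigl(D^G[\mathcal K_{\ell,t}]\bigr)\ \le\ (t^2+1)^d\,a_d\,\theta^{-t}\kappa_d\,b(D).
\]
By \eqref{eq:t0}, the sum \eqref{eq:remaining} is at most $\frac12\kappa_d\,b(D)$. Adding the two cases completes the induction.
\end{proof}

\section{The homology of orbit spaces}

This section deduces the results of the introduction from Theorem~\ref{thm:algebraic}. We take $C_d:=\kappa_d^2$.

\subsection{Finite groups via transfer}\label{subsec:finite}

\begin{proof}[Proof of Theorem~\ref{thm:strata}]
Let $D$ be the cellular chain complex of $X$. The $G$--orbits of cells with stabilizer conjugate to $K$ correspond to the $N_G(K)$--orbits of cells with stabilizer equal to $K$. By \eqref{eq:boundary}, the summand of $D^G$ indexed by $(K)$ is the cellular chain complex of the pair $(X^K/N_G(K),X^{>K}/N_G(K))$. Now apply Theorem~\ref{thm:algebraic}.
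\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for finite $G$]
For $S\le G$, the transfer $H_*(X/G;\F)\to H_*(X/S;\F)$ followed by the projection is multiplication by $|G:S|$; see \cite[Ch.~III]{Bre72}. In characteristic $0$, take $S=1$. In characteristic $p$, take $S$ to be a Sylow $p$--subgroup. If $D$ is the cellular chain complex of $X$, then Lemma~\ref{lem:split}(2) and Theorem~\ref{thm:algebraic} give
\begin{equation}\label{eq:finite}
b(X/G;\F)\ \le\ b(D_S)\ \le\ b(D^S)\ \le\ \kappa_d\,b(X;\F).
\end{equation}
This proves the theorem for finite groups, with the constant $\kappa_d$.
\end{proof}

\subsection{Compact Lie groups}

Since \eqref{eq:finite} is uniform in the group, we can approximate a torus by its finite subgroups. We use two known results, for a closed subgroup $S$ of a compact Lie group $G$ and a finite $G$--CW complex $X$. First, $X$ is $S$--homotopy equivalent to a finite $S$--CW complex of the same dimension \cite{Ill90}. Second, there is a transfer $H^*(X/S;\F)\to H^*(X/G;\F)$ whose composition with the pullback is multiplication by the Euler characteristic $\chi(G/S)$ on $H^*(X/G;\F)$ \cite{Oli82,LMM81}.

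\begin{lem}\label{lem:torus}
If $T$ is a torus and $X$ is a finite $T$--CW complex of dimension at most $d$, then $b(X/T;\F_p)\le\kappa_d\,b(X;\F_p)$.
\end{lem}

\begin{proof}
Let $T_n$ be the $p^n$--torsion subgroup of $T$. By \eqref{eq:finite}, we have $b(X/T_n;\F_p)\le\kappa_d\,b(X;\F_p)$ for all $n$. It therefore suffices to show that the natural map
\[
\varinjlim_n H_*(X/T_n;\F_p)\longrightarrow H_*(X/T;\F_p)
\]
is an isomorphism. By induction over the equivariant cells and the five lemma, we may assume that $X$ is a single orbit, that is, a quotient torus of $T$. The union of the $T_n$ maps onto the $p$--power torsion of $X$. So the $X/T_n$ are tori whose fundamental groups have direct limit $\pi_1(X)\otimes\Z[1/p]$. The homology of a torus is the exterior algebra on its fundamental group. Hence the direct limit above is $\F_p$, concentrated in degree $0$, as required.
\end{proof}

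\begin{proof}[Proof of Theorem~\ref{thm:main} in general]
Betti numbers depend only on the characteristic, so assume first that $\F=\F_p$. Let $T$ be a maximal torus of $G$, and let $S/T$ be a Sylow $p$--subgroup of the finite group $N_G(T)/T$. Since $\chi(G/N_G(T))=1$, the number $\chi(G/S)=|N_G(T):S|$ is prime to $p$. The space $X/T$ has the equivariant homotopy type of a finite $S/T$--CW complex of dimension at most $d$. The transfer, \eqref{eq:finite} and Lemma~\ref{lem:torus} give, in turn,
\[
b(X/G;\F_p)\ \le\ b(X/S;\F_p)\ \le\ \kappa_d\,b(X/T;\F_p)\ \le\ \kappa_d^2\,b(X;\F_p).
\]

For $\F=\Q$, note that $X$ and $X/G$ have finitely generated integral homology. Choose $p$ such that $H_*(X;\Z)$ has no $p$--torsion. Then
\[
b(X/G;\Q)\le b(X/G;\F_p)\le\kappa_d^2\,b(X;\F_p)=\kappa_d^2\,b(X;\Q).\qedhere
\]
\end{proof}

\subsection{Continuous actions}

\begin{proof}[Proof of Theorem~\ref{thm:cech}]
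Call a finite open cover of $X$ a \emph{$G$--cover} if $G$ permutes its members and distinct members of one orbit are disjoint. An element of $G$ which preserves a simplex of the nerve then fixes its vertices, so the nerve is a $G$--CW complex. A refinement of $G$--covers induces an equivariant simplicial map of nerves, unique up to equivariant homotopy. The inverse limits of the homology of the nerves and of their quotients by $G$ are the \v{C}ech homology of $X$ and of $X/G$ \cite[\S III.6]{Bre72}.

The orbit map is open and finite-to-one, so $\dim X/G\le d$. Take fine covers of $X/G$ of multiplicity at most $d+1$, and split the preimage of each member into small disjoint open sets permuted transitively by $G$. This gives a cofinal sequence of $G$--covers whose nerves have dimension at most $d$. Their chain complexes form an inverse sequence of finite-dimensional admissible complexes. The transition maps are equivariant and send each cell to a multiple, possibly zero, of a cell.

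For a $p$--group in characteristic $p$, such a map sends an orbit sum to a multiple of an orbit sum with the same stabilizer, since the coefficient vanishes when the stabilizer grows. So it respects the splitting and the filtration of Lemma~\ref{lem:split}. All choices in Section~\ref{sec:algebra}, namely the normal series, the elements $x_j$ and the collection $\mathcal T$, depend only on the group and the field. Hence all the complexes, direct sum decompositions, exact sequences and spectral sequences used there are natural for the transition maps. The same holds for the transfer.

Inverse limits are exact on sequences of finite-dimensional vector spaces, and on such sequences they commute with the homology of a finite group. The proofs of Section~\ref{sec:algebra} and \S\ref{subsec:finite} therefore remain valid with $H_i$ replaced everywhere by $\varprojlim H_i$. This gives the stated inequality.
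\end{proof}

\subsection{Counting orbit types}

\begin{proof}[Proof of Corollary~\ref{cor:types}]
Suppose first that $p=2$ or that $M$ is orientable. Let $K$ be a point stabilizer. The group $N_G(K)/K$ acts freely on the nonempty manifold $M^K\setminus M^{>K}$. The term of Theorem~\ref{thm:strata} indexed by $(K)$ is the dimension of the Borel--Moore homology of the quotient.

This quotient is orientable over $\F_p$. Indeed, for odd $p$ the normal bundle of $M^K$ has a complex structure, so $M^K$ is orientable, and an element of odd order cannot reverse the orientation of a component. The quotient thus has a nonzero fundamental class. So each conjugacy class of stabilizers contributes at least $1$, and there are at most $\kappa_d\,b(M;\F_p)$ of them.

If $p$ is odd and $M$ is not orientable, lift the action to the orientation cover $\widetilde M$. The stabilizers do not change, and $b(\widetilde M;\F_p)=2\,b(M;\F_p)$ by Poincar\'e duality.
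\end{proof}

\end{document}
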